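\documentclass[11pt, onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\cP}{{\mathcal P}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\ep}{\varepsilon}
\newcommand{\IND}{\mathrm{IND}}
\newcommand{\pmo}{\{-1,1\}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\allowdisplaybreaks

\title{Randomized Communication Complexity of Composition with an Index Gadget of Polylogarithmic Size}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
One party holds $n$ binary vectors of dimension $d$, and another holds a pointer into each of them. They want to evaluate a function of the $n$ bits pointed to. We show that when $d$ is at least a constant times $\log^4 n$, the randomized communication needed is, up to constant factors, $\log d$ times the randomized query complexity of the function. Earlier lifting theorems for randomized communication needed $d$ to be polynomial in $n$. The result follows from a simulation theorem. On suitably correlated inputs, the transcript of a protocol can be sampled exactly by a decision tree whose expected number of queries is bounded in terms of the information cost of the protocol. In this bound, information sent by the holder of the vectors is discounted by a factor $d^{1/4}$. The simulator removes the inputs one sample at a time, each time using a shared direction to reduce a $d$-dimensional correlation to a weak one-dimensional one.
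\end{abstract}

\section{Introduction}
A vector of signs $z\in\pmo^n$ is hidden in the observations of two parties $\cP_1$ and $\cP_2$. For each $1\le i\le n$, $\cP_1$ sees a uniformly random vector $X_i\in\pmo^d$, and $\cP_2$ sees a uniformly random coordinate $J_i$ along with the bit $S_i=z_iX_i(J_i)$. Neither observation alone says anything about $z$, but the parties can recover any one sign by exchanging about $\log d$ bits. They can therefore run any algorithm that reads $q$ signs using about $q\log d$ bits. How large must $d$ be for this to be the best strategy, up to a constant factor, for every question about $z$?

We use this statistical description because it suits the proof. In complexity theory, the question is that of {\em query-to-communication lifting} with the index gadget $\IND_d(x,j)=x(j)$, where $x\in\pmo^d$ and $j\in[d]$. Indeed, $z_i$ is the entry of $(X_i,-X_i)$ selected by $(J_i,S_i)$. Hence every lower bound for our problem is also a worst-case lower bound for composition with $\IND_{2d}$.

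Lifting for deterministic protocols goes back to~\cite{RM99,GPW18}, and holds for $d$ nearly linear in $n$ by~\cite{LMMPZ22}. The first lifting theorem for randomized protocols was proved in~\cite{GPW20}, with $d=n^{256}$. It was extended in~\cite{CFKMP21} to gadgets of low discrepancy on order $\log n$ bits, and in~\cite{MM22} to all gadgets whose discrepancy is polynomially small in $n$. For the index gadget, these theorems all require $d$ to be polynomial in $n$. Bringing $d$ down to a polylogarithm of $n$, or further to a constant, is a well-known open problem; see~\cite{LMMPZ22,BK23} and the discussion of gadget size in~\cite{GSTW23}. Gadgets of constant size are known to lift weaker measures, such as approximate degree~\cite{Sherstov11}, critical block sensitivity~\cite{GP18}, and the classical adversary bound~\cite{ABK21}. Recently, they were shown to suffice for the certificate complexity of a particular family of functions~\cite{Pabbaraju26}. These results do not characterize the randomized communication for a general outer function.

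We settle the polylogarithmic version of the problem for randomized protocols. Specifically, for $d\ge c\log^4 n$ and every partial Boolean function $f$, the randomized communication complexity of $f\circ\IND_d^n$ has the order of $\log d$ times the randomized query complexity of $f$. A similar bound holds for relations. Our simulation reproduces the distribution of the transcript exactly. Furthermore, it is charged only for the information that the parties reveal to each other, and for that of $\cP_1$ at a much lower rate.

One step of our proof resembles an idea of Sahasranand and Tyagi~\cite{ST20}, who tested for correlation between a $d$-dimensional vector and a scalar. They reduced that problem to dimension one by projecting on a shared random direction. This weakens the correlation by a factor $\sqrt d$, and they showed that the resulting factor $d$ in communication cannot be avoided (see also~\cite{HLPS19}). Our reduction takes place inside a simulator, where the factor $d$ works in our favor. To remove the $i$-th sample from the inputs, we draw the direction $J_i$ from shared randomness. Unless $\cP_2$ has spent order $\log d$ bits on describing $J_i$, only about a $1/d$ fraction of what $\cP_1$ reveals about $X_i$ concerns this direction. What remains is a protocol on a pair of weakly correlated bits, and we show how to run it while rarely reading $z_i$. The difficulty is that a request to read $z_i$ must be announced. Its timing reveals order $\log n$ bits about the remaining samples, which may cause further requests. The factor $d$ keeps this feedback under control once $d$ exceeds a power of $\log n$.

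Several ingredients come from earlier work. Our accounting of information follows the direct sum arguments of~\cite{BBCR13,BR14}. The rule for postponing a query in Lemma~\ref{l:postpone} adapts to protocols the online simulation of decision trees in~\cite{BBGM22}, which builds on~\cite{GLSS19}. The estimates in Section~\ref{s:single} are relatives of the information tradeoffs for the index function in~\cite{JRS09,CCKM13,JN14}. Lemma~\ref{l:truncate} is a version of the classical truncation of martingales.

The next section formulates the problem, and Section~\ref{s:results} states the results. The simulator is built in Section~\ref{s:scheme}, except for two estimates that are proved in Section~\ref{s:single}. The lower bounds for communication are derived in Section~\ref{s:lower}. The last section gives an extension and describes what our method leaves open.

{\em Notation.} We write $[d]=\{1,\ldots,d\}$. For a vector $x$, $x(j)$ is its $j$-th coordinate and $x(R)$ is its restriction to $R\subset[d]$. The symbols $\log$ and $\ln$ stand for logarithms to the bases $2$ and $e$. Entropy $H$, mutual information $I$, and Kullback-Leibler divergence $D$ are measured in nats. Finally, $t_+=\max\{t,0\}$, and a ratio $0/0$ is read as $0$.

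\section{Problem setup}
For $z\in\pmo^n$, let $\PP_z$ be the distribution under which $X_1,\ldots,X_n\in\pmo^d$ and $J_1,\ldots,J_n\in[d]$ are independent and uniform, and
\begin{equation}
Y_i=(J_i,S_i),\qquad S_i=z_iX_i(J_i),\qquad 1\le i\le n.
\label{e:model}
\end{equation}
Party $\cP_1$ observes $X^n=(X_1,\ldots,X_n)$ and $\cP_2$ observes $Y^n=(Y_1,\ldots,Y_n)$. In the language of~\cite{ST20}, given $J_i$, the correlation vector between $X_i$ and $S_i$ is $z_i$ times the $J_i$-th standard basis vector.

A {\em task} $f$ assigns to each $z$ a nonempty set of valid outputs in a finite set $\cO$. Partial Boolean functions, that is, composite hypothesis tests about $z$, are a special case.

\begin{definition}
The randomized query complexity $Q_\ep(f)$ is the least $q$ such that some randomized decision tree reads at most $q$ signs and, for every $z$, gives a valid output with probability at least $1-\ep$.

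The randomized communication complexity $C_\ep(f\circ\IND_d^n)$ is the least $\ell$ such that some interactive protocol with shared randomness sends at most $\ell$ bits and, for all inputs $(x_1,\ldots,x_n)$ and $(j_1,\ldots,j_n)$, gives an output valid for $(x_1(j_1),\ldots,x_n(j_n))$ with probability at least $1-\ep$. The output is a function of the communication and the shared randomness.
\end{definition}

Our proof passes through objects that both communicate and query.

\begin{definition}
A {\em protocol with queries} $\pi$ is a finite rooted tree, each of whose internal nodes belongs to $\cP_1$, belongs to $\cP_2$, or is a query node. At a node that belongs to a party, that party draws a child from a distribution depending only on the node and its own input. A query node has a label $i\in[n]$ and two children marked $\pm1$, and the execution moves to the child marked $z_i$. The {\em transcript} $\Pi$ is the leaf reached.

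Suppose that the inputs are a subset of the samples in~\eqref{e:model}, and denote those of $\cP_1$ and $\cP_2$ by $\mathbf X$ and $\mathbf Y$. The {\em information costs} of $\pi$ under $\PP_z$ are
\[
I_1(\pi,z)=I(\Pi;\mathbf X\mid \mathbf Y),\qquad I_2(\pi,z)=I(\Pi;\mathbf Y\mid \mathbf X),
\]
and $q(\pi,z)$ is the expected number of query nodes visited.
\end{definition}

A node may have any finite number of children, and shared randomness is a move of $\cP_1$ that ignores its input. If the parties have no inputs, a protocol with queries is a randomized decision tree. At the other extreme, consider an ordinary randomized protocol in which $\cP_1$ and $\cP_2$ send at most $\ell_1$ and $\ell_2$ bits. It is a mixture of finitely many deterministic protocols, and so is a tree of depth at most $\ell_1+\ell_2+1$ without query nodes. Given the shared randomness and the input of one party, the transcript is determined by the bits of the other. Thus,
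\begin{equation}
I_1(\pi,z)\le \ell_1\ln 2,\qquad I_2(\pi,z)\le \ell_2\ln 2.
\label{e:info-bits}
\end{equation}

\section{Main results}\label{s:results}
We state the simulation theorem first, and then its consequences for communication.

\subsection{Simulation of protocols by decision trees}
\begin{theorem}\label{t:simulation}
There is an absolute constant $d_0$ for which the following holds. Let $\pi$ be a protocol on $(X^n,Y^n)$ with no query nodes and with depth at most $T\ge1$, and let
\[
d\ge\max\left\{d_0,\ \big(14\ln(n+T)\big)^4\right\}.
\]
Then there is a randomized decision tree whose output on every $z\in\pmo^n$ has exactly the distribution of $\Pi$ under $\PP_z$, and whose expected number of queries on $z$ is at most
\[
\frac{84}{\ln d}\left(I_2(\pi,z)+\frac{I_1(\pi,z)}{d^{1/4}}\right)+\exp\left(-\frac{d^{1/4}}2\right).
\]
\end{theorem}
The proof is in Sections~\ref{s:scheme} and~\ref{s:single}. Note that the depth of the protocol enters only through the condition on $d$. The bound on the number of queries depends on the protocol through its information costs alone.

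\subsection{Lower bounds for communication}
The next bound requires the protocol to be correct only on average over $\PP_z$, and it treats the two parties separately.

\begin{theorem}\label{t:asymmetric}
There is a constant $c>0$ for which the following holds for all $n\ge2$ and $d\ge c\log^4n$. Suppose that a randomized protocol, in which $\cP_1$ and $\cP_2$ send at most $\ell_1$ and $\ell_2$ bits, solves a task $f$ with probability at least $1-\ep$ under every $\PP_z$. Then, for every $\delta\in[1/d,1]$,
\[
\ell_2+\frac{\ell_1}{d^{1/4}}\ \ge\ \frac{\delta}{168}\,Q_{\ep+\delta}(f)\,\log d.
\]
\end{theorem}

This yields the lifting theorem.

\begin{theorem}\label{t:lifting}
There is a constant $c>0$ such that for all $n\ge2$, all $d\ge c\log^4n$, and every partial Boolean function $f$ on $\pmo^n$,
\[
C_{1/3}(f\circ\IND_d^n)=\Theta\big(Q_{1/3}(f)\,\log d\big).
\]
For a general task $f$, we have $C_{1/4}(f\circ\IND_d^n)=\Omega(Q_{1/3}(f)\log d)$. The implied constants are absolute.
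\end{theorem}
Both results are proved in Section~\ref{s:lower}.

\section{Our simulator and its analysis}\label{s:scheme}
We build the simulator in three steps. We first treat a protocol in which the behavior of only one party depends on a sign $z_i$. We use this to handle a pair of bits with a weak correlation $\gamma z_i$. We then reduce one $d$-dimensional sample to such a pair.

The following terminology is used throughout. A {\em $1$-flow} is a real function $a$ on the nodes of a tree such that $a(v)=\sum_c a(c)$ at every node $v$ of $\cP_1$, where $c$ runs over the children of $v$, and $a(c)=a(v)$ for each child $c$ of any other node $v$. A {\em $1$-strategy} is a nonnegative $1$-flow with value $1$ at the root. We define $2$-flows and $2$-strategies in the same way.

For a fixed input, the product of the probabilities of the moves of $\cP_1$ on the path to $v$ is a $1$-strategy. Conversely, $\cP_1$ can play any $1$-strategy $u$ by moving from $v$ to $c$ with probability $u(c)/u(v)$. When the parties play $u$ and $w$, a node $v$ whose query answers agree with $z$ is reached with probability $u(v)w(v)$.

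Denote by $\langle\varphi\rangle_z$ the sum of $\varphi$ over the leaves that agree with $z$. Suppose that $\varphi(v)\le\sum_c\varphi(c)$ at the nodes of $\cP_1$, and $\varphi(c)=\varphi(v)$ at the other nodes. Then induction on the tree gives
\begin{equation}
\langle\varphi w\rangle_z\ge\varphi(\mathrm{root})\quad\text{for every $2$-strategy }w.
\label{e:sub}
\end{equation}

We will also need to bound the cost of announcing a time. Let $\Lambda$ be a random leaf in a tree of depth at most $T$. Let $\tau$ be an internal node on the path to $\Lambda$ with probability $p$, and $\tau=\emptyset$ otherwise. Describing $\tau$ by its depth, we get for every $L>0$ that
\begin{equation}
H(\tau\mid\Lambda)\le p\ln\frac{eT}p\le pL+Te^{-L}.
\label{e:time}
\end{equation}
The second inequality holds since $p\ln(eT/p)-pL$ is maximized over $p>0$ at $p=Te^{-L}$.

\subsection{Postponing a query}
Suppose that $\cP_1$ wants to play a strategy $u^+$ if $z_i=1$ and a strategy $u^-$ if $z_i=-1$. It has to read $z_i$ only to the extent that the two differ.

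\begin{lemma}\label{l:postpone}
Let $\cT$ be a tree of depth at most $T$. Suppose that the input of $\cP_1$ determines $1$-strategies $u^+,u^-$ on $\cT$, and the input of $\cP_2$ determines a $2$-strategy $w$. There is a protocol with queries of depth at most $T+2$ with the following properties, for all inputs and all $z$.
\begin{enumerate}
\item Apart from query answers, the transcript consists of a leaf $\Lambda$ of $\cT$, with distribution $u^{z_i}w$, and a variable $\tau$ which is $\emptyset$ or an internal node on the path to $\Lambda$.
\item The queries made are those on the path to $\Lambda$, and one more if $\tau\ne\emptyset$.
\item The probability that $\tau\neq\emptyset$ is $\frac12\langle|u^+-u^-|\,w\rangle_z$.
\end{enumerate}
\end{lemma}
\begin{proof}
Give every node $v$ of $\cP_1$ in $\cT$ one more child, called a {\em request}. It leads to a query of $z_i$, and each answer leads to a fresh copy of the original subtree at $v$. Let $\tau$ be the node at which the request is made, if any. Party $\cP_2$ acts in each copy as it does in $\cT$.

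Let $\underline u=\min\{u^+,u^-\}$. Before a request, $\cP_1$ moves from $v$ to $c$ with probability $\underline u(c)/\underline u(v)$, and makes a request with the remaining probability. This is possible since $\sum_c\underline u(c)\le\underline u(v)$. After learning $\zeta=z_i$, at each of its nodes it draws a child $c$ with probability proportional to $u^\zeta(c)-\underline u(c)$.

We claim that the strategy of $\cP_1$ gives total weight $u^\zeta(v)-\underline u(v)$ to those copies of $v$ that follow a request at a proper ancestor of $v$ and the answer $\zeta$. This holds at the root, and is preserved at nodes that do not belong to $\cP_1$. At a node $v$ of $\cP_1$, the new request adds weight $\underline u(v)-\sum_c\underline u(c)$. The total becomes $\sum_c(u^\zeta(c)-\underline u(c))$, and it is divided among the children as claimed.

Hence $\Lambda$ has distribution $u^\zeta w$, and a request has probability $\langle(u^\zeta-\underline u)w\rangle_z$. This is the total variation distance between the distributions $u^+w$ and $u^-w$ on the leaves that agree with $z$.
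\end{proof}

\subsection{Simulation for a weakly correlated pair of bits}
Suppose next that the parties play strategies $u(1+\sigma A)$ and $w(1+sB)$, where $\sigma$ and $s$ are uniform signs with $\E[\sigma s]=\gamma z_i$. The leaf then has distribution $uw(1+\gamma z_iAB)$. We could make $s$ public and apply Lemma~\ref{l:postpone}, but the probability of a query would be of first order in $A$. The information available to pay for it is only of second order. To do better, we split $A$ and $B$ into dyadic scales, and simulate each scale rarely but with its amplitude magnified. The splitting uses the next lemma.

\begin{lemma}\label{l:truncate}
Let $u$ be a $1$-strategy, let $a$ be a $1$-flow that vanishes at the root, and let $t>0$. There is a $1$-flow $a'$ that vanishes at the root, with $|a'|\le tu$, such that for every $2$-strategy $w$ and every $z$,
\[
\langle|a-a'|\,w\rangle_z\le2\,\langle(|a|-tu)_+\,w\rangle_z.
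\]
\end{lemma}
\begin{proof}
Put $\psi^\pm=(\pm a-tu)_+$ and $\psi=\psi^++\psi^-=(|a|-tu)_+$. Then $\bar a=a-\psi^++\psi^-$ is the point of $[-tu,tu]$ nearest to $a$.

We define $a'$ from the root down. At a node $v$ of $\cP_1$, choose numbers $a'(c)\in[-tu(c),tu(c)]$ that add up to $a'(v)$, in such a way that the differences $a'(c)-\bar a(c)$ are all nonnegative or all nonpositive. This can be done since $|a'(v)|\le t\sum_cu(c)$. Then,
\begin{align*}
\sum_c|a(c)-a'(c)|&\le\sum_c\psi(c)+\Big|a'(v)-\sum_c\bar a(c)\Big|\\
&\le\sum_c\psi(c)+|a'(v)-\bar a(v)|+\Big|\bar a(v)-\sum_c\bar a(c)\Big|.
\end{align*}
The middle term equals $|a(v)-a'(v)|-\psi(v)$. Since $\psi^\pm(v)\le\sum_c\psi^\pm(c)$, the last term is at most $\sum_c\psi(c)-\psi(v)$. Therefore $\varphi=2\psi-|a-a'|$ satisfies $\varphi(v)\le\sum_c\varphi(c)$. It vanishes at the root, and the claim follows from~\eqref{e:sub}.
\end{proof}

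\begin{lemma}\label{l:weak}
Let $L\ge2$ and $0<\gamma\le1/(3L)$, and let $\cT$ have depth at most $T$. Suppose that the input $X'$ of $\cP_1$ determines two $1$-strategies $u(1\pm A)$ on $\cT$, and the input $Y'$ of $\cP_2$ determines two $2$-strategies $w(1\pm B)$, where $|A|,|B|\le1$. There is a protocol with queries of depth at most $T+3$ whose transcript, apart from query answers, consists of a leaf $\Lambda$ of $\cT$ and a variable $\Omega$, and which has the following properties.

Fix any $z$ and any distribution of $(X',Y')$. Let $\E_\circ$ denote expectation over $(X',Y')$ and a leaf drawn from $uw$, and put $\nu=\E_\circ[A^2+B^2]$. Then,
\begin{enumerate}
\item given $(X',Y')$, the leaf $\Lambda$ has distribution $uw(1+\gamma z_iAB)$;
\item the expected number of queries beyond those on the path to $\Lambda$ is at most $12\gamma\nu+e^{-L}$;
\item $I(\Omega;X',Y'\mid\Lambda)\le60\gamma L\nu+(T+1)e^{-L}$.
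\end{enumerate}
\end{lemma}
\begin{proof}
Let $m=\lceil L\rceil$ and $t_k=2^{-k}$. Put $A_0=A$ and $A_{m+1}=0$. For $1\le k\le m$, let $uA_k$ be the flow obtained from $uA$ by Lemma~\ref{l:truncate} with $t=t_k$. Define $B_k$ in the same way. For $0\le k\le m$ we have $|A_k|\le t_k$ and
\begin{equation}
e_k:=\E_\circ|A-A_k|\le2\,\E_\circ(|A|-t_k)_+.
\label{e:ek}
\end{equation}
We record two consequences, which hold for $B$ as well. Since $\sum_kt_k(|A|-t_k)_+\le2A^2$,
\begin{equation}
\sum_{k=0}^mt_k\,\E_\circ|A_k-A_{k+1}|\le3\sum_{k=0}^mt_ke_k+t_m^2\le12\,\E_\circ A^2+4^{-m}.
\label{e:first}
\end{equation}
Also, $A_k^2\le|A_k||A|+t_k|A-A_k|$ implies $A_k^2\le A^2+2t_k|A-A_k|$. Using~\eqref{e:ek} and $t_k(|A|-t_k)_+\le A^2/4$, we get
\begin{equation}
\E_\circ A_k^2\le2\,\E_\circ A^2.
\label{e:second}
\end{equation}

The protocol is as follows.
\begin{enumerate}
\item Using shared randomness, the parties draw a uniform sign $\xi$ and an independent label $\omega$. For $0\le k\le m$, each of the labels $(k,1)$ and $(k,2)$ has probability $2\gamma t_k^2$. These probabilities add up to at most $16\gamma/3<1$, and the rest goes to the label $0$.
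\item If $\omega=0$, they play $u$ and $w$, and we set $\tau=\emptyset$.
\item If $\omega=(k,1)$, they use Lemma~\ref{l:postpone}, with $\cP_1$ playing $u(1+\xi z_iF)$ and $\cP_2$ playing $w(1+\xi G)$, where
\[
F=\frac{A_k-A_{k+1}}{2t_k},\qquad G=\frac{B_k}{t_k}.
\]
\item If $\omega=(k,2)$, they use Lemma~\ref{l:postpone} with their roles exchanged, with $\cP_1$ playing $u(1+\xi F)$ and $\cP_2$ playing $w(1+\xi z_iG)$, where
\[
F=\frac{A_{k+1}}{t_k},\qquad G=\frac{B_k-B_{k+1}}{2t_k}.
\]
\end{enumerate}
These are valid strategies because $uF$ and $wG$ are flows that vanish at the root, and $|F|,|G|\le1$. Let $\Omega=(\omega,\xi,\tau)$.

Given a nonzero label, averaging over $\xi$ shows that $\Lambda$ has distribution $uw(1+z_iFG)$. The first property now follows from the identity
\[
\sum_{k=0}^m\big[(A_k-A_{k+1})B_k+A_{k+1}(B_k-B_{k+1})\big]=AB.
\]

Given $\omega=(k,1)$ and $\xi$, a request has probability $\E_\circ[|F|(1+\xi G)]$, whose average over $\xi$ is $\E_\circ|F|$. Similarly, it has probability $\E_\circ|G|$ given $\omega=(k,2)$. By~\eqref{e:first},
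\begin{equation}
\PP(\tau\ne\emptyset)\le12\gamma\nu+2\gamma4^{-m},
\label{e:request}
\end{equation}
which gives the second property.

Finally, since $(\omega,\xi)$ is independent of the inputs,
\[
I(\Omega;X',Y'\mid\Lambda)\le I(\omega,\xi;\Lambda\mid X',Y')+H(\tau\mid\Lambda).
\]
The first term is at most the expected divergence from $uw$ of the distribution of $\Lambda$ given $(\omega,\xi,X',Y')$. We bound it by the chi-square divergence. For a nonzero label, the latter has average
\[
\E_\circ\big[(F+G)^2+F^2G^2\big]\le3\,\E_\circ[F^2+G^2].
\]
Thus, by~\eqref{e:second},
\begin{align*}
I(\omega,\xi;\Lambda\mid X',Y')&\le6\gamma\sum_{k=0}^m\E_\circ\left[\frac{(A_k-A_{k+1})^2}4+B_k^2+A_{k+1}^2+\frac{(B_k-B_{k+1})^2}4\right]\\
&\le24\gamma(m+1)\nu\le48\gamma L\nu.
\end{align*}
By~\eqref{e:time} and~\eqref{e:request}, $H(\tau\mid\Lambda)\le12\gamma L\nu+(T+1)e^{-L}$. This proves the third property.
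\end{proof}

\subsection{Removing one $d$-dimensional sample}\label{ss:remove}
From here until the end of Section~\ref{s:single}, $d$ exceeds a sufficiently large absolute constant $d_0$, and
\[
L=d^{1/4},\qquad\gamma=\frac{10^{-5}}L,\qquad r=\left\lfloor\frac d2\right\rfloor.
\]
Let $\pi$ be a protocol with queries, of depth at most $T$, whose inputs are the samples $i,\ldots,n$. Write $X$ and $(J,S)$ for the $i$-th sample, $X'$ and $Y'$ for the later ones, and $\zeta=z_i$. We construct a protocol $\pi'$ with inputs $(X',Y')$ that generates the transcript $\Pi$ of $\pi$.

{\em The shared direction.} Given $J$, let $R$ be a uniformly random subset of $[d]\setminus\{J\}$ of size $r$, independent of everything else, and put
\[
W=(R,J,X(R)).
\]
The distribution of $W$ does not depend on $z$, and $W$ is independent of $(X',Y')$. Given $(W,X',Y')$, the sign $\sigma=X(J)$ is uniform and $S=\zeta\sigma$.

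For fixed $(W,X',\sigma)$, let $u^\sigma$ be the average of the strategies of $\cP_1$ over the coordinates of $X$ outside $R\cup\{J\}$. Let $w^s$ be the strategy of $\cP_2$ on the input $((J,s),Y')$. We write
\[
u^\sigma=u(1+\sigma\alpha),\qquad w^s=w(1+s\beta),
\]
where $u$ and $w$ are the averages over the two signs. Given $(W,X',Y',\sigma)$, the transcript $\Pi$ has distribution $u^\sigma w^{\zeta\sigma}$.

{\em The alarm.} We interrupt the protocol before $|\alpha|$ exceeds $\gamma$. Note that $\alpha=0$ at the root. Consider a node $v$ of $\cP_1$ with $|\alpha(v)|\le\gamma$. Put $\eta(c)=1$ for its children with $|\alpha(c)|>\gamma$. For the other children put $\eta(c)=\eta_v$, where $\eta_v$ is the least number in $[0,1]$ for which
\begin{equation}
\Big|\sum_c\eta(c)u(c)\alpha(c)\Big|\le\gamma\sum_c\eta(c)u(c).
\label{e:alarm1}
\end{equation}
Such a number exists because $\eta_v=1$ satisfies~\eqref{e:alarm1}. We also have
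\begin{equation}
\sum_c\eta(c)u(c)\alpha(c)^2\ge\gamma^2\sum_c\eta(c)u(c).
\label{e:alarm2}
\end{equation}
This is immediate if $\eta_v=0$. If $\eta_v>0$, then~\eqref{e:alarm1} is an equality, and~\eqref{e:alarm2} follows from the Cauchy-Schwarz inequality.

Modify the execution as follows. When $\cP_1$ has drawn a child $c$, with probability $\eta(c)$ it withholds $c$ and sends an {\em alarm}. In that case, $\cP_2$ sends $S$, the sign $z_i$ is queried, and $\cP_1$ then sends $c$. No further alarms are raised. The modification does not change $\Pi$.

Let $\Theta$ be the node where the alarm is raised and $\widetilde S$ the sign that is sent; both are $\emptyset$ if there is no alarm. The {\em first phase} ends when $S$ has been sent, or at $\Pi$ if there is no alarm. It is a tree of depth at most $T+1$. Its leaf $\Lambda$ equals $(\Theta,\widetilde S)$ if there is an alarm, and $\Pi$ otherwise.

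Every node of $\pi$ that the first phase can reach has $|\alpha|\le\gamma$, and~\eqref{e:alarm1} gives the corresponding bound at an alarm. Hence, the strategies of the two parties in the first phase have the form
\[
\tilde u(1+\sigma\gamma A)\quad\text{and}\quad\tilde w(1+sB),\qquad|A|,|B|\le1.
\]
At a leaf without an alarm, $A=\alpha/\gamma$ and $B=\beta$. The function $\tilde uA$ is a $1$-flow vanishing at the root, so $\tilde u(1\pm A)$ are $1$-strategies. Averaging over $\sigma$, we find that $\Lambda$ has distribution
\begin{equation}
\tilde u\tilde w\,(1+\gamma z_iAB)
\label{e:phase}
\end{equation}
given $(W,X',Y')$. This is the form required by Lemma~\ref{l:weak}.

{\em The protocol $\pi'$.}
\begin{enumerate}
\item The parties draw $W$ from shared randomness.
\item They generate $\Lambda$ using Lemma~\ref{l:weak}. This also produces $\Omega$.
\item If $\Lambda$ contains an alarm, they query $z_i$ and set $s=\widetilde S$ and $\sigma=z_is$. Party $\cP_1$ draws a child $c$ of $\Theta$ with probability proportional to $\eta(c)u^\sigma(c)$. From $c$, the parties continue $\pi$ with the strategies $u^\sigma$ and $w^s$.
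\end{enumerate}
The description of $\pi'$ does not depend on $z$, and its depth is at most $T+7$. For a fixed $z$, its transcript is equivalent to $(W,\Pi,\Theta,\widetilde S,\Omega)$, and $(X',Y',W,\Pi,\Theta,\widetilde S)$ has the same distribution as in the modified execution of $\pi$. Moreover, $\Pi$ and $\Omega$ are independent given $(W,X',Y',\Lambda)$.

To analyze $\pi'$, fix $z$ and define the following quantities for $\pi$:
\begin{align*}
g_1&=I(\Pi;X\mid W,S,X',Y'),\\
g_2&=I(\Pi;J\mid X,X'),\\
g_3&=I(X(J);Y'\mid\Pi,W,X').
\end{align*}
As we will see, $\Delta=g_1/L+g_2+g_3$ measures the information that is freed by removing the sample. The cost of removing it will be expressed through
\begin{equation}
\Phi=\begin{cases}1,&\text{if there is an alarm,}\\ \alpha(\Pi)^2/\gamma^2,&\text{otherwise,}\end{cases}
\qquad\quad\mu=\E[X(J)\mid\Pi,W,X',Y'].
\label{e:phi}
\end{equation}
Note that $0\le\Phi\le1$. The next lemma is where the dimension is used. We prove it in Section~\ref{s:single}.

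\begin{lemma}\label{l:single}
For $d\ge d_0$, we have $\E\Phi\le41\Delta/\ln d$ and $\E\mu^2\le33\Delta$.
\end{lemma}

We can now show that the freed information pays for the new queries and for everything that $\pi'$ reveals in addition to $\Pi$.

\begin{lemma}\label{l:step}
Let $\Psi=I_2+I_1/L$. For $d\ge d_0$ and every $z$,
\[
q(\pi',z)+\frac{84}{\ln d}\Psi(\pi',z)\le q(\pi,z)+\frac{84}{\ln d}\Psi(\pi,z)+(3T+5)e^{-L}.
\]
\end{lemma}
\begin{proof}
We begin with lower bounds for the costs of $\pi$. Conditioning on $R$ does not change $I_1(\pi,z)$. Revealing $X(R)$, then $X'$, and then the rest of $X$, we get
\begin{equation}
I_1(\pi,z)\ge I(\Pi;X'\mid W,S,Y')+g_1\ge I(\Pi;X'\mid W,Y')+g_1,
\label{e:old1}
\end{equation}
where the last step uses the independence of $S$ and $(W,X',Y')$. Next, $S$ is a function of $(J,X)$, and $X$ is independent of $Y'$ given $(W,X')$. Therefore,
\begin{align}
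I_2(\pi,z)&=g_2+I(\Pi;Y'\mid W,X,X')\nonumber\\
&=g_2+I(\Pi,X;Y'\mid W,X')\nonumber\\
&\ge g_2+I(\Pi;Y'\mid W,X')+g_3.
\label{e:old2}
\end{align}

Let $p\le\E\Phi$ be the probability of an alarm. Let $\nu$ be the quantity in Lemma~\ref{l:weak} for the first phase, averaged over $W$. We claim that
\begin{equation}
\nu\le120\Delta.
\label{e:nu}
\end{equation}
By Bayes' rule, $\mu=(\alpha+\zeta\beta)/(1+\zeta\alpha\beta)$, with $\alpha$ and $\beta$ evaluated at $\Pi$. If there is no alarm, then $|\alpha|\le\gamma$, and so $|\beta|\le(1+\gamma)|\mu|+|\alpha|$. It follows that $B^2\le3\mu^2+\Phi$. This bound also holds when there is an alarm, and in both cases $A^2\le\Phi$. By~\eqref{e:phase} and Lemma~\ref{l:single},
\[
\nu\le\frac{\E[A^2+B^2]}{1-\gamma}\le\frac{2\,\E\Phi+3\,\E\mu^2}{1-\gamma}\le120\Delta.
\]

We turn to the costs of $\pi'$, and consider the additional variables in order. By~\eqref{e:time}, $H(\Theta\mid\Pi)\le pL+Te^{-L}$. Furthermore, $\Theta$ is generated from $(W,X',\Pi)$ by independent coins, so that
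\[
I(\Theta;Y'\mid W,\Pi,X')=0.
\]
Thus the time of the alarm is charged to $\cP_1$ only. Next, $H(\widetilde S\mid\Theta)\le p\ln2$. Lastly, the conditional independence of $\Pi$ and $\Omega$, together with Lemma~\ref{l:weak}, gives
\[
I(\Omega;X',Y'\mid W,\Pi,\Theta,\widetilde S)\le I(\Omega;X',Y'\mid W,\Lambda)\le\kappa:=60\gamma L\nu+(T+2)e^{-L}.
\]
By the chain rule,
\begin{align*}
I_1(\pi',z)&\le I(\Pi;X'\mid W,Y')+pL+Te^{-L}+p\ln2+\kappa,\\
I_2(\pi',z)&\le I(\Pi;Y'\mid W,X')+p\ln2+\kappa.
\end{align*}
Combining these with~\eqref{e:old1} and~\eqref{e:old2}, we obtain
\begin{align}
\Psi(\pi',z)&\le\Psi(\pi,z)-\Delta+3p+2\kappa+Te^{-L}\nonumber\\
&\le\Psi(\pi,z)-\frac\Delta2+(3T+4)e^{-L}.
\label{e:drop}
\end{align}
Here we used $3p\le\Delta/4$, which holds by Lemma~\ref{l:single}, and $120\gamma L\nu\le0.144\,\Delta$, which holds by~\eqref{e:nu}.

The new queries are those made in Lemma~\ref{l:weak} and the one that follows an alarm. Hence,
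\[
q(\pi',z)-q(\pi,z)\le p+12\gamma\nu+e^{-L}\le\frac{42\Delta}{\ln d}+e^{-L}.
\]
The lemma follows upon adding $84/\ln d\le1$ times~\eqref{e:drop}.
\end{proof}

\subsection{Proof of Theorem~\ref{t:simulation}}
Apply the construction to the samples $1,\ldots,n$ in turn. Every protocol along the way has depth at most $T+7n$. The last one has no inputs, so it is a randomized decision tree and has $\Psi=0$. For every $z$, its leaf determines a variable with the distribution of $\Pi$ under $\PP_z$. By Lemma~\ref{l:step}, its expected number of queries is at most
\[
\frac{84}{\ln d}\Psi(\pi,z)+n(3T+21n+5)e^{-L}.
\]
Since $L\ge14\ln(n+T)$, we have $n(3T+21n+5)\le26(n+T)^2\le e^{L/2}$, which completes the proof.\qed

\section{Proof of the bounds for a single sample}\label{s:single}
In this section we prove Lemma~\ref{l:single}, keeping the notation of Section~\ref{ss:remove}. The idea is to compare the true direction with a {\em decoy} direction, about which $\cP_2$ knows nothing.

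Let $(R,K)$ be uniform over the pairs with $|R|=r$ and $K\in[d]\setminus R$, independent of $(X,X',Y')$. We consider two experiments. In the true experiment $\PP$, we set $J=K$. In the decoy experiment $\PP^*$, we draw $J$ uniformly from $R$. In both, $S=\zeta X(J)$, and $\Pi$ is obtained by running $\pi$. Also, in both we put $W=(R,K,X(R))$, and define $u$, $\alpha$, the alarm, and $\Phi$ as before, with $K$ as the direction. Expectation under $\PP^*$ is denoted by $\E^*$.

Along the decoy direction, information is diluted by a factor of order $d$.

\begin{lemma}\label{l:decoy}
We have $\gamma^2\,\E^*\Phi\le\E^*\alpha(\Pi)^2\le8g_1/d$.
\end{lemma}
\begin{proof}
Under $\PP^*$, the input of $\cP_2$ is a function of $(W,J,Y')$. Given $(W,J,X',Y')$, the transcript is therefore generated by $u$ and a fixed $2$-strategy. Consequently, $\alpha$ is a martingale along the path, and
\begin{equation}
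\alpha(\Pi)=\E^*[X(K)\mid\Pi,W,J,X',Y']=\E^*[X(K)\mid\Pi,W,X'].
\label{e:posterior}
\end{equation}
In particular, given also that the path passes through $c$, the mean of $\alpha(\Pi)^2$ is at least $\alpha(c)^2$. By~\eqref{e:alarm2}, its mean given an alarm is at least $\gamma^2$. This proves the first inequality.

For the second, we work in the true experiment. Given $(W,S,X',Y')$, the $d-r-1\ge d/4$ coordinates of $X$ outside $R\cup\{J\}$ are independent uniform signs. Let $K'$ be the index of one of them, chosen uniformly. By the superadditivity of mutual information for independent variables and Pinsker's inequality,
\[
g_1\ge\frac d8\,\E\Big[\E[X(K')\mid\Pi,W,S,X',Y',K']^2\Big].
\]
Let $R'$ be obtained from $R$ by replacing a uniformly random element with $J$. Adding $R'$ to the conditioning changes nothing, and $X(R')$ is then determined. By Jensen's inequality, the right side does not increase if we condition only on $(\Pi,R',K',X(R'),X')$. By symmetry, $(R',K',J)$ has the distribution that $(R,K,J)$ has under $\PP^*$. The claim now follows from~\eqref{e:posterior}.
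\end{proof}

To pass from the decoy to the true direction, we need an elementary fact.

\begin{lemma}\label{l:pointer}
Let $\lambda$ be a distribution on $[d]$, and let $D_\lambda$ be its divergence from the uniform distribution. Let $K$ have distribution $\lambda$, and let $R$ be a uniformly random subset of $[d]\setminus\{K\}$ of size $r$. For $d\ge d_0$ and $M=d^{1/8}$,
\[
\PP\left(\lambda(K)>M\,\frac{\lambda(R)}r\right)\le\frac{40D_\lambda}{\ln d}.
\]
\end{lemma}
\begin{proof}
We have $D_\lambda=\frac1d\sum_j\phi(d\lambda(j))$, where $\phi(t)=t\ln t-t+1\ge0$. Call $k$ heavy if $d\lambda(k)>M/8$. Since $\phi(t)\ge t(\ln t-1)$, the probability that $K$ is heavy is at most $D_\lambda/(\ln(M/8)-1)$.

Now fix a value of $K$ that is not heavy. The event in question then requires $\lambda(R)<1/16$. The mean of $\lambda(R)$ is $r(1-\lambda(K))/(d-1)\ge1/4$. As we are sampling without replacement, its variance is at most $\sum_j(\lambda(j)-1/d)^2$. The function
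\[
\frac{\phi(t)}{(t-1)^2}=\int_0^1\frac{1-s}{1+s(t-1)}\,ds
\]
is decreasing, so it is at least $(\ln d-1)/d$ on $[0,d]$. It follows that
\[
\sum_j\left(\lambda(j)-\frac1d\right)^2\le\frac{D_\lambda}{\ln d-1}.
\]
By Chebyshev's inequality, $\lambda(R)<1/16$ has probability at most $29D_\lambda/(\ln d-1)$. For large $d$, the sum of the two bounds is at most $40D_\lambda/\ln d$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:single}]
Let $P_j$ be the distribution of $\Pi$ given $(X,X')$ and $J=j$. The variables $(R,K,X,X')$ have the same distribution in the two experiments. Given them, $\Pi$ has distribution $P_K$ under $\PP$, and $P_R:=\frac1r\sum_{j\in R}P_j$ under $\PP^*$. The conditional mean of $\Phi$ given these variables and $\Pi$ is the same $[0,1]$-valued function in both experiments. Therefore,
\[
\E\Phi\le M\,\E^*\Phi+\PP\big(P_K(\Pi)>MP_R(\Pi)\big).
\]
Let $\lambda$ be the distribution of $J$ given $(\Pi,X,X')$. It is proportional to $j\mapsto P_j(\Pi)$, and $\E D_\lambda=g_2$. Lemmas~\ref{l:decoy} and~\ref{l:pointer} now give
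\[
\E\Phi\le\frac{8Mg_1}{\gamma^2d}+\frac{40g_2}{\ln d}\le\left(\frac{8\cdot10^{10}}{d^{1/8}}+\frac{40}{\ln d}\right)\Delta\le\frac{41\Delta}{\ln d},
\]
where we used $g_1\le L\Delta$ and $g_2\le\Delta$.

For the second bound, let $\bar\mu=\E[X(J)\mid\Pi,W,X']$. By Pinsker's inequality,
\begin{equation}
\E\mu^2=\E\bar\mu^2+\E(\mu-\bar\mu)^2\le\E\bar\mu^2+2g_3.
\label{e:split}
\end{equation}
We bound $\E\bar\mu^2$ using the metric $h(P,P')=\|\sqrt P-\sqrt{P'}\|_2$, which satisfies $h(P,P')^2\le D(P\|P')$. With $\bar P=\frac1d\sum_jP_j$, we have $\E D(P_K\|\bar P)=g_2$, and $\E D(P_R\|\bar P)\le g_2$ by convexity. Let $P$ and $P^*$ be the distributions of $(\Pi,W,X',X(K))$ in the two experiments. By the triangle and data processing inequalities,
\[
h(P,P^*)\le2\sqrt{g_2}.
\]
Let $P_-$ and $P_-^*$ be their images under the map that negates $X(K)$. A direct computation and~\eqref{e:posterior} give
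\begin{align*}
h(P,P_-)^2&=2\,\E\big[1-\sqrt{1-\bar\mu^2}\big]\ge\E\bar\mu^2,\\
h(P^*,P^*_-)^2&=2\,\E^*\big[1-\sqrt{1-\alpha(\Pi)^2}\big]\le2\,\E^*\alpha(\Pi)^2.
\end{align*}
Since $h(P,P_-)\le2h(P,P^*)+h(P^*,P^*_-)$, Lemma~\ref{l:decoy} yields
\[
\E\bar\mu^2\le32g_2+4\,\E^*\alpha(\Pi)^2\le32g_2+\frac{32g_1}d.
\]
Together with~\eqref{e:split}, this gives $\E\mu^2\le33\Delta$.
\end{proof}

\section{Proof of lower bounds for communication}\label{s:lower}
\subsection{Proof of Theorem~\ref{t:asymmetric}}
Put $\ell=\ell_2+\ell_1/d^{1/4}$. We may assume that $Q_{\ep+\delta}(f)\ge1$. Since $Q_{\ep+\delta}(f)\le n$, we may also assume that $\ell<n\log d$. The protocol then has depth at most $1+nd^{1/4}\log d\le nd$. If $c$ is large enough, the condition of Theorem~\ref{t:simulation} holds with $T=nd$, and $\exp(-d^{1/4}/2)\le\delta/2$.

By that theorem and~\eqref{e:info-bits}, there is a randomized decision tree that solves $f$ with error at most $\ep$, and whose expected number of queries on every $z$ is at most
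\[
\bar q=\frac{84\,\ell}{\log d}+\frac\delta2.
\]
Stop it when it attempts more than $\bar q/\delta$ queries. By Markov's inequality, this adds at most $\delta$ to the error. Thus,
\[
Q_{\ep+\delta}(f)\le\frac{84\,\ell}{\delta\log d}+\frac12\le\frac{84\,\ell}{\delta\log d}+\frac{Q_{\ep+\delta}(f)}2,
\]
which gives the claimed bound.\qed

\subsection{Proof of Theorem~\ref{t:lifting}}
For the upper bound, each query can be answered by sending a pointer and one bit.

For the lower bound, consider~\eqref{e:model} in dimension $d'=\lfloor d/2\rfloor$. Party $\cP_1$ forms $x_i=(X_i,-X_i)$, and appends a $1$ if $d$ is odd. Party $\cP_2$ sets $j_i=J_i$ if $S_i=1$, and $j_i=J_i+d'$ otherwise. Then $x_i(j_i)=z_i$. A protocol for $f\circ\IND_d^n$ with error $1/4$ therefore solves $f$ with error $1/4$ under every $\PP_z$. Theorem~\ref{t:asymmetric} with $\delta=1/12$ gives
\[
C_{1/4}(f\circ\IND_d^n)=\Omega\big(Q_{1/3}(f)\log d\big).
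\]
For a partial Boolean function, a majority vote over a constant number of repetitions reduces the error from $1/3$ to $1/4$, which completes the proof.\qed

\section{Extensions and discussion}
Lemma~\ref{l:weak} can also be used without the reduction in dimension. This gives a simulation for scalar observations with small correlations.

\begin{theorem}
Let $(X_i,Y_i)$, $1\le i\le n$, be independent pairs of uniform signs with $\E[X_iY_i]=\gamma z_i$. Consider a protocol with no query nodes and with depth at most $T\ge1$. If $0<\gamma\le1/(12000\ln(n+T))$, then its transcript can be sampled exactly by a randomized decision tree whose expected number of queries on $z$ is at most
\[
168\,\gamma\,I(\Pi;X^n,Y^n)+\exp\left(-\frac1{1680\gamma}\right),
\]
where the mutual information is computed under $z$.
\end{theorem}
\begin{proof}
Put $L=1/(840\gamma)\ge14\ln(n+T)$. To remove the $i$-th pair, write the strategies as $u(1+X_iA)$ and $w(1+Y_iB)$, and apply Lemma~\ref{l:weak}. Given the transcript and the other inputs $(X',Y')$, the means of $X_i$ and $Y_i$ are
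\[
\frac{A+\gamma z_iB}{1+\gamma z_iAB}\quad\text{and}\quad\frac{B+\gamma z_iA}{1+\gamma z_iAB}.
\]
Applying Pinsker's inequality to each and averaging, we get
\[
I(\Pi;X_i,Y_i\mid X',Y')\ge\frac{(1-\gamma)^2}{4(1+\gamma)}\,\nu\ge\frac\nu7.
\]
Since $60\gamma L=1/14$, the information $I$ between the transcript and the inputs decreases by at least $\nu/14-(T'+1)e^{-L}$, where $T'\le T+3n$ is the current depth. The expected number of queries $q$ increases by at most $12\gamma\nu+e^{-L}$. So each step increases $q+168\gamma I$ by at most $(T'+2)e^{-L}$, and the $n$ steps together increase it by at most $e^{-L/2}$.
\end{proof}

We end with three questions that our argument does not answer. The first is whether Theorem~\ref{t:lifting} holds for constant $d$. We did not optimize the exponent $4$ or the constants, but some power of $\log n$ is inherent in our accounting. Each announcement is charged order $\log n$ bits in~\eqref{e:time}, and only the dimension is available to offset this charge.

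The second concerns gadgets that are small on both sides. Here the alphabet of $\cP_2$ has polylogarithmic size, while $\cP_1$ holds polylogarithmically many bits per sample. The proof relies on this imbalance, and so it does not cover, for instance, the inner product of two strings of order $\log\log n$ bits.

The third concerns deterministic protocols. Our simulator is randomized even when the protocol is not, and thus Theorem~\ref{t:simulation} does not give the corresponding characterization of deterministic communication.

\end{document}
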